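# The Andreotti–Grauert theorem has no converse, even with corners or with a loss of convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge1$ we construct an explicit smooth quasi-affine variety on which every coherent analytic sheaf has vanishing cohomology in all degrees $\ge2$, but which is not $n$-convex, even with corners. We deduce exactly which pairs of integers occur as the cohomological and the geometric completeness index of a complex manifold. The proof adapts Lempert's argument that a maximum principle forces an invariant construction to be monotone.

## 1. Introduction

Let $X$ be a complex manifold of dimension $d$. A real $C^2$ function on an open subset of $X$ is *$q$-convex* if its Levi form has at least $d-q+1$ positive eigenvalues at each point. An *exhaustion* is a continuous function $\psi:X\to\mathbb R$ whose sublevel sets $\{\psi\le c\}$ are compact. The manifold $X$ is called

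- *$q$-complete* if it has a $q$-convex exhaustion;
- *$q$-convex with corners* if it has an exhaustion which, outside a compact set, is locally the maximum of finitely many $q$-convex functions [DF, P1];
- *cohomologically $q$-complete* if $H^i(X,\mathcal F)=0$ for all $i\ge q$ and all coherent analytic sheaves $\mathcal F$.

The second condition is the weakest of the usual convexity conditions. It follows from $q$-completeness, from $q$-completeness with corners, and from $q$-convexity.

Write $\operatorname{comp}(X)$ and $\operatorname{coh}(X)$ for the least $q\ge1$ for which $X$ is $q$-complete, respectively cohomologically $q$-complete. Andreotti and Grauert [AG] proved in 1962 that
$$\operatorname{coh}(X)\le \operatorname{comp}(X).$$
The converse problem, often called the Andreotti–Grauert conjecture, asks whether the vanishing of cohomology produces a convex exhaustion.

### Previous results

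The converse holds for $q=1$, where both conditions characterize Stein manifolds. It holds for $q=d$, since a connected noncompact manifold is $d$-complete (Greene–Wu [GW]). It holds for domains with $C^2$ boundary in Stein manifolds (Eastwood–Vigna Suria [ES]).

In the negative direction, Alaoui's preprint [A1] states that for each $d\ge3$ some domain in $\mathbb C^d$ is cohomologically $(d-1)$-complete but not $(d-1)$-complete; see also [A2]. We do not use these results. The statement of [A1] concerns smooth exhaustions, and by [GW] the two indices there differ by exactly one.

There are also counterexamples to two related problems on projective varieties. Ottem [O] found $q$-ample line bundles that are not $q$-positive. Liu and Wan [LW], building on Du and Xie [DX], found a surface with ample normal bundle in a fourfold whose complement is $3$-convex but not $2$-convex. That complement contains a compact threefold, so it is not cohomologically $2$-complete.

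To my knowledge, both of the following weaker forms of the converse were open.

1. Is a cohomologically $q$-complete manifold $q$-complete *with corners*?
2. Is it $Q$-complete for *some* $Q$ depending only on $q$?

### New results

Both answers are negative, already for $q=2$, and even if the two weakenings are combined.

**Theorem 1.** For every $n\ge1$ there is a smooth connected quasi-affine variety $M_n$ of dimension $n^2+3n+1$ with the following properties.

(a) $H^i(M_n,\mathcal F)=0$ for all $i\ge2$ and all coherent analytic sheaves $\mathcal F$.

(b) $M_n$ is $(n+1)$-complete, but it is not $n$-convex with corners.

(c) $M_n$ is a union of $n+1$ affine open sets, but it is not a union of $n$ Stein open sets.

For $n\ge2$, parts (a) and (b) also disprove the converse of the Andreotti–Grauert finiteness theorem for $q$-convex manifolds.

**Theorem 2.** For all integers $2\le p\le q$ there is a smooth connected quasi-projective variety $X$ with $\operatorname{coh}(X)=p$ and $\operatorname{comp}(X)=q$ which is not $(q-1)$-convex with corners. Consequently the pairs $(\operatorname{coh}(X),\operatorname{comp}(X))$ realized by complex manifolds are exactly $(1,1)$ and the pairs $(p,q)$ with $2\le p\le q$.

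### Method

Lempert [L, §4] shows that no $\mathrm{GL}$-equivariant way of assigning ellipsoids to convex bodies preserves pseudoconvexity of families. He first puts two bodies into a family over a disc, where the maximum principle forces the assignment to be monotone. He then plays this monotonicity against equivariance under a noncompact group.

We use this scheme with polynomial curves in place of bodies, translations of the parameter in place of $\mathrm{GL}$, and $n$-dimensional balls in place of discs. A function on $M_n$ is a translation-invariant functional of polynomial curves and some auxiliary data. Two families over balls, with a translation between them, force a monotonicity that no exhaustion can have.

The additional idea is to choose the translation separately at each boundary point of the first ball, as a root of a polynomial. The maximum principle does not require this choice to be continuous.

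Other ingredients are classical. The equation $a\cdot\gamma=1$ below is Jouanolou's device. Non-Stein quotients of free $\mathbb C$-actions appear in Winkelmann [W]. Section 3 uses the relative de Rham resolution, as in Buchdahl [B].

## 2. The manifold

Fix $n\ge1$. For $a,v\in\mathbb C^{n+1}$ put $a\cdot v=\sum_{i=0}^n a_iv_i$ and $a^{[6]}=(a_0^6,\dots,a_n^6)$. We write $|a|$ for the Euclidean norm, so that $|a^{[6]}|\le|a|^6$.

Let $\mathcal P$ be the vector space of polynomial maps $\gamma:\mathbb C\to\mathbb C^{n+1}$ of degree at most $n$. Define
$$W=\{(a,\gamma,y)\in\mathbb C^{n+1}\times\mathcal P\times\mathbb C^{n+1}:\ a\cdot\gamma(w)=1\text{ for all }w\in\mathbb C\}.$$
This is a closed algebraic subset of a vector space, and $a\ne0$ on $W$. The additive group $\mathbb C$ acts on $W$ by
$$s*(a,\gamma,y)=\big(a,\ \gamma(\,\cdot+s),\ y+s\,a^{[6]}\big).\tag{1}$$
We set $M=M_n=W/\mathbb C$ and denote the quotient map by $\pi$.

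**Lemma 3.** $W$ is a Stein manifold. The quotient $M$ is a smooth connected quasi-affine variety of dimension $n^2+3n+1$, covered by $n+1$ affine open sets. The map $\pi$ is a locally trivial principal $\mathbb C$-bundle.

*Proof.* Let $W_i=W\cap\{a_i\ne0\}$ and $S_i=W_i\cap\{y_i=0\}$. The action gives an isomorphism $\mathbb C\times S_i\to W_i$, whose inverse has $s=y_i/a_i^6$. On $W_i$ the equation $a\cdot\gamma=1$ expresses the $i$-th component of $\gamma$ in terms of the others, which are arbitrary. Hence
$$S_i\cong\{a\in\mathbb C^{n+1}:a_i\neq0\}\times\mathbb C^{n(n+1)}\times\mathbb C^n.\tag{2}$$
So $W$ is smooth and affine, and therefore Stein.

The sets $\pi(W_i)\cong S_i$ are charts of $M$ with algebraic transition maps, and $\pi$ is trivial over each of them. By (2), the morphism $a:M\to\mathbb C^{n+1}\setminus\{0\}$ is locally trivial with fibre $\mathbb C^{n^2+2n}$. Thus $M$ is separated, connected, and of the stated dimension. It is quasi-affine because the nonvanishing sets of the global regular functions $a_i$ are affine and cover it. ∎

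**Lemma 4.** For every $b\ge0$, the manifold $M\times\mathbb P^b$ is $(n+b+1)$-complete.

*Proof.* Consider the map $[a]:M\to\mathbb P^n$. Over $V_i=\{a_i\ne0\}\subset\mathbb P^n$, formula (2) identifies $M$ with $V_i\times\mathbb C^*\times\mathbb C^{n^2+2n}$. In the fibre coordinates $(a_i,\xi)$ put
$$\theta_i=|a_i|^2+|a_i|^{-2}+|\xi|^2.$$
Let $(\chi_i)$ be a smooth partition of unity on $\mathbb P^n$ with $\operatorname{supp}\chi_i\subset V_i$, and put $\theta=\sum_i\chi_i([a])\theta_i$.

The set $\{\theta\le c\}$ lies in the union of the compact sets $\{\chi_i([a])\ge\frac1{n+1},\ \theta_i\le(n+1)c\}$. So $\theta$ is an exhaustion. Its pullback to $M\times\mathbb P^b$ is an exhaustion which is strictly plurisubharmonic on the fibres of $M\times\mathbb P^b\to\mathbb P^n\times\mathbb P^b$. These fibres have codimension $n+b$, so the pullback is $(n+b+1)$-convex. ∎

## 3. Vanishing of cohomology

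**Proposition 5.** Let $\pi:W\to M$ be any holomorphic principal $\mathbb C$-bundle over a complex manifold, with $W$ Stein. Then $M$ is cohomologically $2$-complete. More generally, $M\times\mathbb P^b$ is cohomologically $(b+2)$-complete.

*Proof.* Let $\mathcal F$ be a coherent analytic sheaf on $M$, and put $\mathcal G=\pi_*\pi^*\mathcal F$. The vector field $D$ generating the action annihilates $\pi^{-1}\mathcal O_M$. It therefore acts on $\pi^*\mathcal F=\mathcal O_W\otimes_{\pi^{-1}\mathcal O_M}\pi^{-1}\mathcal F$. We claim that
$$0\longrightarrow\mathcal F\longrightarrow\mathcal G\xrightarrow{\ D\ }\mathcal G\longrightarrow0\tag{3}$$
is exact.

Let $V\subset M$ be a Stein open set over which $W\cong V\times\mathbb C$ and over which there is a presentation $\mathcal O^\alpha\to\mathcal O^\beta\to\mathcal F\to0$. Such sets form a basis of the topology. The presentation pulls back to a presentation of $\pi^*\mathcal F$. By Cartan's Theorem B on $V$ and on $V\times\mathbb C$, both presentations stay exact on global sections. Hence
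$$\mathcal G(V)=\mathcal O(V\times\mathbb C)\otimes_{\mathcal O(V)}\mathcal F(V).$$
The sequence of $\mathcal O(V)$-modules
$$0\to\mathcal O(V)\to\mathcal O(V\times\mathbb C)\xrightarrow{\partial/\partial s}\mathcal O(V\times\mathbb C)\to0$$
is exact, and integration from $0$ to $s$ splits it. It therefore stays exact after tensoring with $\mathcal F(V)$. This proves (3).

Theorem B on the sets $V\times\mathbb C$ also gives $R^j\pi_*\pi^*\mathcal F=0$ for $j\ge1$. Since $W$ is Stein, it follows that
$$H^i(M,\mathcal G)=H^i(W,\pi^*\mathcal F)=0\qquad(i\ge1).$$
The long exact sequence of (3) now gives $H^i(M,\mathcal F)=0$ for $i\ge2$.

Finally let $\mathcal E$ be coherent on $M\times\mathbb P^b$, and let $\mathrm{pr}$ be the projection to $M$. The sheaves $R^j\mathrm{pr}_*\mathcal E$ are coherent by Grauert's direct image theorem. They vanish for $j>b$, because $V\times\mathbb P^b$ is a union of $b+1$ Stein open sets when $V$ is Stein. The Leray spectral sequence gives $H^i(M\times\mathbb P^b,\mathcal E)=0$ for $i\ge b+2$. ∎

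## 4. The maximum principle on balls

An *$n$-ball* in a complex manifold $X$ is a holomorphic immersion $f$ into $X$ of a neighbourhood of a closed Euclidean ball $B\subset\mathbb C^n$ centred at $0$. A continuous function $\psi$ on $X$ *satisfies* $(\mathrm{MP}_n)$ if
$$\psi(f(0))\le\max_{\partial B}\psi\circ f\qquad\text{for every $n$-ball } f.$$

The next lemma is standard in substance. For part (ii), compare [P2].

**Lemma 6.** The manifold $X$ has an exhaustion satisfying $(\mathrm{MP}_n)$ in each of the following cases:

(i) $X\times\mathbb P^b$ is $(n+b)$-convex with corners for some $b\ge0$;

(ii) $X$ is a union of $n$ Stein open sets.

*Proof.* (i) Let $\varphi$ be an exhaustion as in the definition, and let $c$ be an upper bound for $\varphi$ on the exceptional compact set. Then
$$\psi(x)=\max\Big\{c,\ \max_{t\in\mathbb P^b}\varphi(x,t)\Big\}$$
is an exhaustion of $X$. Suppose that it violates $(\mathrm{MP}_n)$ for some $f$, and put $F=f\times\mathrm{id}$. Then $\varphi\circ F$ attains its maximum over $B\times\mathbb P^b$ at an interior point $u$, and this maximum exceeds $c$.

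Near $F(u)$ there is therefore an $(n+b)$-convex function $\varphi_1\le\varphi$ with equality at $F(u)$. The function $\varphi_1\circ F$ has a local maximum at $u$. So the Levi form of $\varphi_1$ is nonpositive on the image of $dF_u$, which has dimension $n+b$. This contradicts $(n+b)$-convexity.

(ii) Let $X=\Omega_1\cup\dots\cup\Omega_n$. Fix a Riemannian metric and let $\delta_i=\min\{1,\operatorname{dist}(\cdot,X\setminus\Omega_i)\}$. Choose smooth strictly plurisubharmonic exhaustions $\varphi_i$ of $\Omega_i$. After composing them with rapidly increasing convex functions, we may assume $e^{-\varphi_i}\le\delta_i^3$. Extend $e^{-\varphi_i}$ by zero and put $h=\sum_i e^{-\varphi_i}$. Then $h$ is continuous and positive, and $\psi=-\log h$ is an exhaustion.

It suffices to show that $h\circ f$ has no local minimum for any $n$-ball $f$. Suppose it has one at $z_0$, and let $I=\{i:f(z_0)\in\Omega_i\}$. The terms with $i\notin I$ are $O(|z-z_0|^3)$. Hence $v=\sum_{i\in I}e^{-\varphi_i\circ f}$ has a critical point at $z_0$ with positive semidefinite Hessian.

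The equation $\partial v(z_0)=0$ is a nontrivial linear relation among the at most $n$ covectors $\partial(\varphi_i\circ f)(z_0)$, $i\in I$. They therefore annihilate a common vector $\xi\ne0$ in $\mathbb C^n$. At $z_0$ we obtain
$$\operatorname{Levi}(v)(\xi)=-\sum_{i\in I}e^{-\varphi_i\circ f}\operatorname{Levi}(\varphi_i\circ f)(\xi)<0,$$
a contradiction. ∎

## 5. Monotonicity

We return to $M=M_n$.

**Proposition 7.** No exhaustion of $M$ satisfies $(\mathrm{MP}_n)$.

Given $(a,\gamma,y)\in W$, put $r=|a|$ and $e=\bar a/r$. Define the *rescaled curve* of this point by
$$g(\zeta)=r\,\gamma(r^{-5}\zeta)=\sum_{j=0}^n g_j\zeta^j,\qquad g_j\in\mathbb C^{n+1}.$$
Then $|e|=1$ and $a\cdot e=a\cdot g(\zeta)=r$ for all $\zeta$. We measure the nonconstant part of $g$ by the seminorm
$$\|g\|=\sum_{j=1}^n|g_j|.$$

Let $|\sigma|\le1$. By (1), acting with $s=r^{-5}\sigma$ replaces $g$ by $g(\,\cdot+\sigma)$ and moves $y$ by at most $r$. The binomial theorem gives
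$$\|g(\,\cdot+\sigma)\|\le2^n\|g\|.\tag{4}$$

Set $\rho=12n\,4^n$. For $r>0$ define two subsets of $W$:
$$K_r=\{\,|a|=r,\quad |g_0|\le4\rho^2,\quad \|g\|\le1,\quad |y|\le r\,\},$$
$$L_r=\{\,|a|=r,\quad |g_0|\le2,\quad \|g\|\le\rho^3/2,\quad |y|\le2r\,\}.$$
Both are compact. Both are nonempty, since they contain the points with $|a|=r$, $g\equiv e$ and $y=0$.

The first family of balls makes $g_0$ small at the cost of enlarging $\|g\|$.

**Lemma 8.** Let $x\in K_r\setminus L_r$. There is an $n$-ball $f$ in $M$ with $f(0)=\pi(x)$ and $f(\partial B)\subset\pi(L_r)$.

*Proof.* Write $x=(a,\gamma,y)$. Since $x\in K_r\setminus L_r$, we have $|g_0|>2$, so $g_0\ne e$. For $z\in\mathbb C^n$ put
$$p_z(\zeta)=z_1\zeta+\dots+z_n\zeta^n,\qquad g^z(\zeta)=g(\zeta)+p_z(\zeta)\,(e-g_0),$$
and let $\gamma^z(w)=r^{-1}g^z(r^5w)$. Since $a\cdot(e-g_0)=0$, the point $x^z=(a,\gamma^z,y)$ lies in $W$. Its rescaled curve is $g^z$.

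Put $f(z)=\pi(x^z)$, so that $f(0)=\pi(x)$. If $a_i\neq0$, then $x^z$ is moved into the chart $S_i$ by the group element $-y_i/a_i^6$, which does not depend on $z$. In this chart $f$ is therefore an injective affine map, hence an immersion. We take $B=\{|z|\le2^n\}$.

Let $|z|=2^n$. We claim that
$$p_z(\sigma)=1\quad\text{for some }\sigma\text{ with }|\sigma|\le1.$$
Otherwise $1-p_z(\zeta)=\prod_{k=1}^n(1-\alpha_k\zeta)$ with all $|\alpha_k|<1$, where some $\alpha_k$ may be zero. This gives $|z_j|\le\binom nj$, and hence $|z|\le\sum_j|z_j|\le2^n-1$, a contradiction.

Choose such a $\sigma$ and put $x'=(r^{-5}\sigma)*x^z$. Then $\pi(x')=f(z)$, and the rescaled curve of $x'$ is $G=g^z(\,\cdot+\sigma)$. Its constant term is
$$G_0=g^z(\sigma)=e+\big(g(\sigma)-g_0\big),$$
so $|G_0|\le1+\|g\|\le2$. By (4),
$$\|G\|\le2^n\big(1+n2^n(4\rho^2+1)\big)\le6n\,4^n\rho^2=\rho^3/2.$$
The $y$-component of $x'$ has norm at most $2r$, and $a$ is unchanged. Thus $x'\in L_r$. ∎

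The second family increases $|a|$ and makes $\|g\|$ small again.

**Lemma 9.** Let $x\in L_r$. There is an $n$-ball $f$ in $M$ with $f(0)=\pi(x)$ and $f(\partial B)\subset\pi(K_{\rho r})$.

*Proof.* Write $x=(a,\gamma,y)$. Let $H=\{z\in\mathbb C^{n+1}:z\cdot e=0\}\cong\mathbb C^n$ be the Hermitian orthogonal complement of $a$. For $z\in H$ define a linear map of $\mathbb C^{n+1}$ by
$$T_zv=v-(z\cdot v)\,e.$$
Since $a\cdot e=r$ and $z\cdot e=0$, we have $(a+rz)\cdot T_zv=a\cdot v$. Therefore
$$x^z=(a+rz,\ T_z\gamma,\ y)\in W.$$
The map $f(z)=\pi(x^z)$ is holomorphic, and $f(0)=\pi(x)$. It is an immersion because its composition with $a:M\to\mathbb C^{n+1}$ is one. We take $B=\{z\in H:|z|^2\le\rho^2-1\}$.

Let $z\in\partial B$. Then $|a+rz|=\rho r$, and $T_z$ has operator norm at most $1+|z|\le2\rho$. The rescaled curve of $x^z$ is
$$G(\zeta)=\rho r\,T_z\gamma\big((\rho r)^{-5}\zeta\big)=\rho\,T_z\,g(\rho^{-5}\zeta).$$
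Hence
$$|G_0|\le\rho\cdot2\rho\cdot2=4\rho^2,\qquad \|G\|\le\rho^{-4}\cdot2\rho\cdot\frac{\rho^3}{2}=1.$$
Also $|y|\le2r\le\rho r$. Thus $x^z\in K_{\rho r}$. ∎

*Proof of Proposition 7.* Let $\psi$ be a continuous function on $M$ satisfying $(\mathrm{MP}_n)$. By Lemmas 8 and 9, for every $r>0$,
$$\max_{\pi(K_r)}\psi\ \le\ \max_{\pi(L_r)}\psi\ \le\ \max_{\pi(K_{\rho r})}\psi.$$
Put $c=\max_{\pi(K_1)}\psi$. By induction, $\{\psi\le c\}$ contains the nonempty set $\pi(K_{\rho^{-\nu}})$ for every integer $\nu\ge0$. The continuous function $1/|a|$ on $M$ equals $\rho^\nu$ on that set. So $\{\psi\le c\}$ is not compact, and $\psi$ is not an exhaustion. ∎

## 6. Proofs of the theorems

*Proof of Theorem 1.* Lemma 3 gives the variety $M_n$ and its affine cover. Part (a) is Proposition 5. The $(n+1)$-completeness is Lemma 4 with $b=0$. The negative assertions in (b) and (c) follow from Proposition 7 and Lemma 6. ∎

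*Proof of Theorem 2.* Put $b=p-2$, $n=q-p+1$ and $X=M_n\times\mathbb P^b$. Then $n+b=q-1$. By Lemma 4, $X$ is $q$-complete. By Proposition 7 and Lemma 6(i), it is not $(q-1)$-convex with corners. So $\operatorname{comp}(X)=q$.

Proposition 5 gives $\operatorname{coh}(X)\le p$. For the reverse inequality, note that $H^1(M_n,\mathcal O)\ne0$. Otherwise the principal $\mathbb C$-bundle $W\to M_n$ would have a holomorphic section. That section would embed $M_n$ as a closed submanifold of $W$, so $M_n$ would be Stein, contrary to Theorem 1(b).

Let $\mathcal K$ be the pullback to $X$ of the canonical bundle of $\mathbb P^b$. Its only nonzero direct image on $M_n$ is $R^b\mathrm{pr}_*\mathcal K\cong\mathcal O$. Thus
$$H^{p-1}(X,\mathcal K)\cong H^1(M_n,\mathcal O)\ne0,$$
and $\operatorname{coh}(X)=p$.

The pair $(1,1)$ is realized by $\mathbb C$. No other pairs occur, because $\operatorname{coh}\le\operatorname{comp}$ by [AG], and a manifold with $\operatorname{coh}=1$ is Stein and hence $1$-complete. ∎

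**Remarks.**

1. For every $q\ge2$ and every $d\ge q+9$, the $d$-dimensional manifold $M_2\times\mathbb C^{d-q-9}\times\mathbb P^{q-2}$ is cohomologically $q$-complete by Proposition 5. It is not $q$-convex with corners, because its closed submanifold $M_2\times\mathbb P^{q-2}$ is not. We have not determined the least dimension in which such an example exists.

2. The failure is not detected by homotopy type. By (2), $M_n$ is a bundle with contractible fibres over $\mathbb C^{n+1}\setminus\{0\}$, so it is homotopy equivalent to $S^{2n+1}$.
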